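\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tu}{\tilde u}
\newcommand{\tA}{\tilde A}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\supp}{supp}
\allowdisplaybreaks

\begin{document}

\title{Aronson bounds for nonlocal operators with a general L\'evy measure}
\author{Claude}
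\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider symmetric nonlocal operators obtained from a symmetric L\'evy generator by inserting a bounded, measurable, time-dependent coefficient. We show that the L\'evy density $q_t$, run at slightly faster and slower speeds, bounds their fundamental solutions from above and below if and only if $t\mapsto q_t(0)$ is doubling. For the upper bound the ellipticity needed is only coercivity of the energy form. This extends a theorem of Kassmann and Weidner from the fractional Laplacian to its full range of validity. As a consequence we prove the conjecture of Kassmann, Kim and Kumagai on stable L\'evy measures, with constants independent of the spectral measure.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Let $\Gamma$ be the fundamental solution of a uniformly parabolic second order equation in divergence form with measurable coefficients, and let $g_t$ be the heat kernel of the Laplacian. Aronson's theorem \cite{Aro68} can be written as
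\begin{equation}\label{eq:Aronson}
c\,g_{\lambda'(s-\eta)}(y-x)\le \Gamma(y,s;x,\eta)\le C\,g_{\Lambda'(s-\eta)}(y-x).
\end{equation}
In this form the statement makes sense when the Laplacian is replaced by the generator of any symmetric L\'evy process, even if nothing explicit is known about its transition density.

Kassmann and Weidner \cite{KaWe23} proved the upper half of \eqref{eq:Aronson} for the fractional Laplacian. If a symmetric, time-dependent jumping kernel satisfies $k(t;x,y)\le\Lambda|x-y|^{-d-\alpha}$ and its energy dominates the $H^{\alpha/2}$-seminorm on every ball, then
\begin{equation}\label{eq:KW}
p(y,s;x,\eta)\le C(s-\eta)^{-\frac d\alpha}\Big(1+\frac{|x-y|^\alpha}{s-\eta}\Big)^{-\frac{d+\alpha}{\alpha}}.
\end{equation}
Much less is known for anisotropic or singular L\'evy measures. Kassmann, Kim and Kumagai \cite{KKK22} conjectured that a symmetric Markov process whose jump intensity is comparable to that of a non-degenerate stable process has a heat kernel comparable to the stable density. In this article we determine all symmetric L\'evy processes with bounded densities for which \eqref{eq:Aronson} holds, and we deduce the conjecture.

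\subsection{Main results}
Let $\nu$ be a symmetric measure on $\R^d\setminus\{0\}$ with $\int (1\wedge|z|^2)\,\nu(\mathrm dz)<\infty$, and set
\[
\psi(\xi)=\int(1-\cos(\xi\cdot z))\,\nu(\mathrm dz),\qquad q_t(x)=(2\pi)^{-d}\int e^{-t\psi(\xi)}\cos(\xi\cdot x)\dd\xi .
\]
Let $0<T\le\infty$. Our only assumption on $\nu$ is that, for some $D\ge1$,
\begin{equation}\label{D}\tag{D}
q_t(0)\le D\,q_{2t}(0)<\infty,\qquad t\in(0,T).
\end{equation}
Then $q_t$ is the bounded, continuous transition density of the L\'evy process with exponent $\psi$. We study the operators
\[
L_tu(x)=\mathrm{p.v.}\int\big(u(x+z)-u(x)\big)\,a(t;x,x+z)\,\nu(\mathrm dz),
\]
where $a:(0,T)\times\R^d\times\R^d\to[0,\infty)$ is Borel and $a(t;x,y)=a(t;y,x)$. They are defined through the forms
\[
\cE_t(f,g)=\frac12\iint\big(f(x+z)-f(x)\big)\big(g(x+z)-g(x)\big)\,a(t;x,x+z)\,\nu(\mathrm dz)\dd x .
\]
We write $\cE$ for the form with $a\equiv1$, abbreviate $\cE(f)=\cE(f,f)$, and put $\cF=\{f\in L^2(\R^d):\cE(f)<\infty\}$. Given $0<\lambda\le\Lambda$, we consider the conditions
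\begin{align}
a&\le\Lambda,\label{aup}\tag{$a_\le$}\\
\cE_t(f)&\ge\lambda\,\cE(f),\qquad f\in\cF,\ t\in(0,T),\label{coer}\tag{$\cE_\ge$}\\
a&\ge\lambda.\label{alow}\tag{$a_\ge$}
\end{align}
Condition \eqref{alow} implies \eqref{coer}, while \eqref{coer} allows $a$ to vanish on large sets. The fundamental solution $p(y,s;x,\eta)$ is the integral kernel of the map $u(\eta)\mapsto u(s)$ for the equation $\partial_tu-L_tu=0$.

\begin{theorem}\label{thm:main}
\begin{enumerate}
\item[(i)] Assume \eqref{D}, \eqref{aup}, \eqref{coer}, and let $\Lambda'>\Lambda$. Then the fundamental solution exists, and there is $C=C(D,\lambda,\Lambda,\Lambda')$ such that for all $0\le\eta<s<T$ and a.e.\ $x,y\in\R^d$
\begin{equation}\label{eq:upper}
p(y,s;x,\eta)\le C\,q_{\Lambda'(s-\eta)}(y-x).
\end{equation}
\item[(ii)] Assume \eqref{D}, \eqref{aup}, \eqref{alow}, and let $0<\lambda'<\lambda$. Then there is $c=c(D,\lambda,\Lambda,\lambda')>0$ such that for all $0\le\eta<s<T$ and a.e.\ $x,y\in\R^d$
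\begin{equation}\label{eq:lower}
p(y,s;x,\eta)\ge c\,q_{\lambda'(s-\eta)}(y-x).
\end{equation}
\item[(iii)] Conversely, let $q_t(0)<\infty$ for all $t>0$. If \eqref{eq:upper} holds for $a\equiv\Lambda$ and some $\Lambda'>\Lambda$, or if \eqref{eq:lower} holds for $a\equiv\lambda$ and some $0<\lambda'<\lambda$, then \eqref{D} holds for some $D$.
\end{enumerate}
\end{theorem}

The constants depend on $\nu$ and on the dimension only through $D$. Condition \eqref{D} is unaffected, apart from the value of $D$, if $\psi$ is replaced by a comparable function. It holds with $D=|\det N|$ whenever an invertible matrix $N$ satisfies $\psi(N\xi)\ge2\psi(\xi)$ for all $\xi$. Thus it covers all non-degenerate stable measures, their sums, and their truncated and tempered versions. For $\psi(\xi)=|\xi|^\alpha$ we have $D=2^{d/\alpha}$. In that case (i) gives \eqref{eq:KW}, with coercivity required only on the whole space, and the constants in \eqref{eq:upper} and \eqref{eq:lower} are uniform as $\alpha\nearrow2$.

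In general one cannot take $\Lambda'<\Lambda$ or $\lambda'>\lambda$. Indeed, if $\nu\neq0$ has bounded support, then
\[
\int e^{\xi\cdot x}q_t(x)\dd x=\exp\Big(t\int(\cosh(\xi\cdot z)-1)\,\nu(\mathrm dz)\Big).
\]
Hence $q_t\le Cq_{t'}$ forces $t\le t'$, and constant coefficients give counterexamples. We do not decide the borderline cases $\Lambda'=\Lambda$ and $\lambda'=\lambda$. For stable measures, on the other hand, no change of time is needed.

\begin{theorem}\label{thm:stable}
Let $\alpha\in(0,2)$ and let $\nu$ be a symmetric $\alpha$-stable L\'evy measure that is not concentrated on a hyperplane. Assume \eqref{aup} and \eqref{alow}. Then there is $C=C(d,\alpha,\lambda,\Lambda)$ such that for all $0\le\eta<s<T$ and a.e.\ $x,y\in\R^d$
\[
C^{-1}q_{s-\eta}(y-x)\le p(y,s;x,\eta)\le C\,q_{s-\eta}(y-x).
\]
The upper bound remains true with \eqref{coer} in place of \eqref{alow}.
\end{theorem}

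For time-independent $a$ this is the conjecture of \cite{KKK22}. A non-symmetric reference process is treated at the end of Section~\ref{sec:method}. We also show there that for the model operator $\sum_i(-\partial_i^2)^{\alpha_i/2}$, with arbitrary $\alpha_i\in(0,2)$, conditions \eqref{aup} and \eqref{alow} imply
\begin{equation}\label{eq:product}
p(y,s;x,\eta)\asymp\prod_{i=1}^d\Big((s-\eta)^{-1/\alpha_i}\wedge\frac{s-\eta}{|x_i-y_i|^{1+\alpha_i}}\Big).
\end{equation}
We use no regularity theory, which is why the estimates are stated almost everywhere. They hold everywhere whenever $p$ has a continuous version.

We now compare these results with earlier work. For time-independent kernels comparable to $|x-y|^{-d-\alpha}$, two-sided bounds go back to \cite{BaLe02,ChKu03}, and \cite{BGK09} obtains the upper bound from a Nash inequality. Other radial profiles are treated in \cite{ChKu08,CKK11,CKW21}, among many further articles. Several of these works, and also \cite[Section 4]{KaWe23}, apply to metric measure spaces. Our proof uses translations and says nothing about that setting.

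For time-dependent kernels, \eqref{eq:KW} was proved in \cite{MaMi13} under a pointwise lower bound, and in \cite{KaWe23} under coercivity. Liao and Weidner \cite{LiWe25} constructed the fundamental solution, whose existence is assumed in \cite{KaWe23}, and proved the matching lower bound under \eqref{alow}. Auscher and Niebel \cite{AuNi26} established a kinetic version of the upper bound. All of these results concern $\nu(\mathrm dz)=|z|^{-d-\alpha}\dd z$.

The conjecture of \cite{KKK22} was known for the stable measure on the coordinate axes, where the lower bound is due to Xu \cite{Xu13} and the upper bound to \cite{KKK22}, and for unions of cones, by Kang \cite{Kan21}. The iteration scheme of \cite{KKK22} was adapted in \cite{KiWa22} to a more general profile, the same on each axis, and in \cite{KaKa21} to processes that diffuse in some coordinates. These proofs concern time-independent coefficients and use the explicit shape of $q_t$. We are not aware of an earlier result for general spectral measures, whose densities can behave very irregularly \cite{Wat07}.

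\subsection{Strategy of proof}
Aronson's argument rests on the monotonicity of a weighted $L^2$-norm. In \cite{KaWe23} an explicit weight is constructed for the operator with truncated jumps, and the long jumps are restored afterwards. For a general $\nu$ there is no explicit candidate for the weight, and we let the equation produce one.

Let $u$ solve the forward and $\tu$ the backward equation on $(0,1)$, normalized so that $w=u\tu$ is a probability density. Let $W=m*w$ be a mollification of $w$ at the spatial scale that corresponds to time $1$. Let $v$ be a positive solution of a second equation, whose coefficient exceeds $\Lambda$. With $S(w)=\int w\log w$, we show that, after a change of time in $v$, the quantity
\begin{equation}\label{eq:functional}
\int w\log u-\theta(t)\big(S(w)-S(W)\big)-\int W\log v
\end{equation}
increases by at most a constant while $\theta$ decreases from $1$ to $0$. Two facts make this work. First, $\cE(\sqrt W)\le\cE(\sqrt m)$, whatever $u$ and $\tu$ are. This integrated bound takes the place of the pointwise Li--Yau inequality whose failure is pointed out in \cite[Section 1.3]{KaWe23}, and it makes truncation unnecessary. Second, $S(w)-S(W)$ is controlled by a localized logarithmic Sobolev inequality, which is where \eqref{D} enters.

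The outcome is a comparison between two equations, Theorem~\ref{thm:comp}. If the second equation has a constant coefficient, it yields \eqref{eq:upper}. If the first one does, it yields \eqref{eq:lower}, once it is combined with a version of Nash's $G$-bound \cite{Nas58,FaSt86}.

Several ingredients are classical. The number $1/\theta$ plays the role of the time-dependent Lebesgue exponent in the method of Gross and Davies \cite{Dav89}. The density $w$ is the marginal of a Schr\"odinger bridge \cite{Leo14}, and Lemma~\ref{lem:entropy} is an instance of the general relative entropy identity \cite{MMP05}. We also use the IMS localization formula and the ground state representation, as in \cite{FrSe08}. The proof of Lemma~\ref{lem:poincare} is in the spirit of the Lyapunov function method \cite{BBCG08}.

\subsection{Outline}
Section~\ref{sec:prelim} sets up the Cauchy problem and proves the localized logarithmic Sobolev inequality. Theorems~\ref{thm:main} and~\ref{thm:stable} are proved in Section~\ref{sec:method}. In Section~\ref{sec:ext} we add a diffusion part and weaken \eqref{coer}. Two auxiliary lemmas are proved in Section~\ref{sec:app}.

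\section{Preliminaries}\label{sec:prelim}

We write $f_x=f(x)$. Let $\mu$ be the image of $\frac12\dd x\,\nu(\mathrm dz)$ under $(x,z)\mapsto(x,x+z)$, so that
\[
\cE_t(f,g)=\int(f_y-f_x)(g_y-g_x)\,a\dd\mu .
\]
We use this notation also for functions outside $L^2$. The measure $\mu$ is symmetric and invariant under $(x,y)\mapsto(x+z,y+z)$, and $\cE(f)=(2\pi)^{-d}\int\psi|\hat f|^2$ on $L^2$. A Lipschitz function of finitely many elements of $\cF$ belongs to $\cF$ if it vanishes at the origin.

For a bounded time interval $I$ let $\cW=L^2(I;\cF)\cap H^1(I;\cF')\subset C(\bar I;L^2)$. We need the following standard chain rule. Let $U\in\cW^k$ take values in a closed convex set that contains $0$. Let $\Phi$ have a Lipschitz gradient on this set, with $\Phi(0)=0$ and $\nabla\Phi(0)=0$. Then $\int\Phi(U)\dd x$ is absolutely continuous in time and
\begin{equation}\label{eq:chain}
\frac{\mathrm d}{\mathrm dt}\int\Phi(U)\dd x=\sum_i\langle\partial_tU_i,\partial_i\Phi(U)\rangle .
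\end{equation}
To see this, mollify $U$ in time. The time derivatives converge strongly in $L^2_{loc}(I;\cF')$. The functions $\partial_i\Phi(U^\eps)$ are bounded in $L^2_{loc}(I;\cF)$ and converge in $L^2_{loc}(I;L^2)$, so they converge weakly in the former space.

Assume \eqref{aup} and \eqref{coer}. By Lions' theorem \cite[Theorem 10.9]{Bre11}, for each $f\in L^2$ there is a unique $u\in\cW$ on $(\eta,s)$ with $u(\eta)=f$ and
\[
\langle\partial_tu,\phi\rangle+\cE_t(u,\phi)=0\qquad\text{for a.e.\ $t$ and all }\phi\in\cF .
\]
We write $u(t)=P_{\eta,t}f$. Formula \eqref{eq:chain} with $\Phi(u)=(\pm u-c)_+^2$, $c\ge0$, shows that $P_{\eta,s}$ preserves positivity and contracts the $L^\infty$-norm. With $\Phi(u,\tu)=u\tu$ it shows that $P^*_{\eta,s}$ is the solution operator for the time-reversed coefficient. Hence both operators also contract the $L^1$-norm. The next two lemmas are proved in Section~\ref{sec:app}.

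\begin{lemma}[conservation of mass]\label{lem:mass}
Assume \eqref{aup} and \eqref{coer}. If $0\le f\in L^1\cap L^\infty$, then $\int P_{\eta,s}f=\int f$.
\end{lemma}

\begin{lemma}\label{lem:stable}
Let $\nu$ be as in Theorem~\ref{thm:stable}. There is $C=C(d,\alpha)$ such that $q_{2t}\le Cq_t$ on $\R^d$ for all $t>0$. Moreover, $q_t\le(t'/t)^{d/\alpha}q_{t'}$ for $0<t\le t'$.
\end{lemma}

For functions $v>0$ and $W\ge0$ we define
\[
\cR(v,W)=\int\Big(\sqrt{W_yv_x/v_y}-\sqrt{W_xv_y/v_x}\Big)^2\dd\mu .
\]
The integrand equals $(\sqrt{W_y}-\sqrt{W_x})^2-(v_y-v_x)(W_y/v_y-W_x/v_x)$. Let $\cE^b_t$ denote the form with a coefficient $b$, where $\lambda_1\le b\le\Lambda_1$. If $v$, $W/v$ and $\sqrt W$ have finite energy, then $\cR(v,W)<\infty$ and
\begin{equation}\label{eq:picone}
\cE^b_t(v,W/v)\le\Lambda_1\cE(\sqrt W)-\lambda_1\cR(v,W).
\end{equation}

Replacing $\nu$ by $(s-\eta)\nu$ and $a(t)$ by $a(\eta+(s-\eta)t)$ turns $q_t$ into $q_{(s-\eta)t}$. It therefore suffices to prove \eqref{eq:upper} and \eqref{eq:lower} for $\eta=0$ and $s=1$, under the assumption
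\begin{equation}\label{D1}\tag{D$_1$}
q_t(0)\le D\,q_{2t}(0)<\infty,\qquad 0<t\le1 .
\end{equation}
Put $n=\log_2D$. Since $q_t(0)$ is decreasing, iteration of \eqref{D1} gives
\begin{equation}\label{eq:poly}
q_r(0)\le D(1+1/r)^n\,q_1(0),\qquad r>0.
\end{equation}

\begin{definition}
Let $M\ge1$. An even probability density $m$ is an \emph{$M$-mollifier} if
\[
\cE(\sqrt m)\le M,\qquad m\le Mq_1(0),\qquad\Big(\int\sqrt m\Big)^2\le\frac M{q_1(0)} .
\]
\end{definition}

For such $m$ we have $m\log m\in L^1$, and Jensen's inequality gives
\begin{equation}\label{eq:Sm}
S(m)=\int m\log m\ge-2\log\int\sqrt m\ge\log\frac{q_1(0)}M .
\end{equation}
Let $w$ be a probability density and $W=m*w$. By the triangle inequality in $L^2(w\dd z)$ we have $(\sqrt{W_y}-\sqrt{W_x})^2\le\int(\sqrt{m_{y-z}}-\sqrt{m_{x-z}})^2w_z\dd z$. Hence
\begin{equation}\label{eq:fisher}
\cE(\sqrt{W+\delta})\le\cE(\sqrt W)\le M,\qquad\delta>0 .
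\end{equation}

\begin{lemma}\label{lem:moll}
Assume \eqref{D1} and let $\tau\in(0,1]$. Then $m=q_\tau^2/q_{2\tau}(0)$ is an $M$-mollifier with $M=M(D,\tau)$, and $m\le Dq_\tau$.
\end{lemma}

\begin{proof}
We have $\int q_\tau^2=q_{2\tau}(0)$ and $q_\tau\le q_\tau(0)\le Dq_{2\tau}(0)$. So $\int m=1$ and $m\le Dq_\tau$, and \eqref{eq:poly} bounds $m/q_1(0)$. Next, $(\int\sqrt m)^2=1/q_{2\tau}(0)\le D/q_1(0)$. Finally, $\tau\psi e^{-2\tau\psi}\le e^{-\tau\psi}$ gives $\cE(\sqrt m)\le D/\tau$.
\end{proof}

To avoid questions of integrability we regularize the entropy. For $\delta>0$ and $r\ge0$ let
\[
\beta_\delta(r)=(r+\delta)\log(r+\delta)-\delta\log\delta,\qquad S_\delta(W)=\int\beta_\delta(W)\dd x .
\]
Then
\begin{equation}\label{eq:beta}
r\log r\le\beta_\delta(r)\le r\log(r+\delta)+r .
\end{equation}

\begin{lemma}[localized logarithmic Sobolev inequality]\label{lem:LS}
Assume \eqref{D1}, \eqref{aup}, \eqref{coer}. Let $m$ be an $M$-mollifier, let $w$ be a bounded probability density with $\sqrt w\in\cF\cap L^1$, and let $W=m*w$. Then for all $t$ and all $r,\delta>0$
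\[
S(w)-S_\delta(W)\le r\,\cE_t(\sqrt w)+r\Lambda M+\log(DM)+n\log\Big(1+\frac1{\lambda r}\Big).
\]
\end{lemma}

\begin{proof}
We use \cite[Theorem 2.2.3]{Dav89}. If a symmetric Markov semigroup $T_t$ with Dirichlet form $\mathcal Q$ satisfies $\|T_t\|_{2\to\infty}\le e^{N(t)}$, with $N$ continuous and decreasing, then
\[
\int F^2\log F\le t\,\mathcal Q(F)+N(t)\|F\|_2^2+\|F\|_2^2\log\|F\|_2
\]
for all $t>0$ and all $0\le F\in L^1\cap L^\infty$ in the form domain. For convolution with $q_t$ we have $e^{2N(t)}=q_{2t}(0)$. Taking $2t=\lambda r$ and using \eqref{coer}, we get for $0\le F\in\cF\cap L^1\cap L^\infty$
\begin{equation}\label{eq:LS}
S(F^2)\le\|F\|_2^2\log\|F\|_2^2+r\,\cE_t(F)+\|F\|_2^2\log q_{\lambda r}(0).
\end{equation}
We apply this to $F^z(x)=\sqrt{w(x)m(z-x)}$. Then $\|F^z\|_2^2=W(z)$ and $\int S((F^z)^2)\dd z=S(w)+S(m)$. Moreover,
\[
\int(F^z_y-F^z_x)^2\dd z=(\sqrt{w_y}-\sqrt{w_x})^2+\sqrt{w_xw_y}\,\big\|\sqrt m(\cdot+y-x)-\sqrt m\big\|_2^2 .
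\]
Since $\int\sqrt{w_xw_{x+h}}\dd x\le1$ for every $h$, it follows that $\int\cE_t(F^z)\dd z\le\cE_t(\sqrt w)+\Lambda M$. We integrate \eqref{eq:LS} in $z$ and use \eqref{eq:beta} to obtain
\[
S(w)+S(m)\le S_\delta(W)+r\,\cE_t(\sqrt w)+r\Lambda M+\log q_{\lambda r}(0).
\]
The claim follows from \eqref{eq:poly} and \eqref{eq:Sm}.
\end{proof}

\section{An entropic Aronson method}\label{sec:method}

\subsection{Comparison of two equations}
For $j,c\ge0$ let $\ell(j,c)=j\log(j/c)-j+c\in[0,\infty]$, where $\ell(0,c)=c$ and $\ell(j,0)=\infty$ for $j>0$.

\begin{lemma}\label{lem:entropy}
Assume \eqref{aup} and \eqref{coer} on $(0,1)$, and let $0\le f,g\in L^1\cap L^\infty$. Put
\[
u(t)=P_{0,t}f,\qquad\tu(t)=P_{t,1}^*g,\qquad w=u\tu,\qquad j_{xy}=u_x\tu_y,
\]
and $A(t)=\int w\log u$, $\tA(t)=\int w\log\tu$. Then $w\in\cW$, the functions $A$ and $\tA$ are absolutely continuous on $[0,1]$, and for a.e.\ $t$ and all $\phi\in\cF$
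\begin{align}
\langle\partial_tw,\phi\rangle&=\int(j_{xy}-j_{yx})(\phi_y-\phi_x)\,a\dd\mu,\label{eq:w}\\
-A'&=\int\big[\ell(j_{xy},w_y)+\ell(j_{yx},w_x)\big]\,a\dd\mu,\label{eq:A}\\
\tA'&=\int\big[\ell(j_{xy},w_x)+\ell(j_{yx},w_y)\big]\,a\dd\mu.\label{eq:tA}
\end{align}
\end{lemma}

\begin{proof}
Since $u$ and $\tu$ are bounded, $w\in L^2(0,1;\cF)$. For $\phi\in\cF\cap L^\infty$, \eqref{eq:chain} gives
\[
\frac{\mathrm d}{\mathrm dt}\int w\phi=-\cE_t(u,\tu\phi)+\cE_t(\tu,u\phi),
\]
which expands to the right-hand side of \eqref{eq:w}. We have $|j_{xy}-j_{yx}|\le\|u\|_\infty|\tu_y-\tu_x|+\|\tu\|_\infty|u_y-u_x|$, so this right-hand side defines an element of $L^2(0,1;\cF')$. By density, $w\in\cW$ and \eqref{eq:w} holds.

Next, $\beta_\delta(r)-\beta_\delta(r')-\beta_\delta'(r')(r-r')=\ell(r+\delta,r'+\delta)$. Therefore \eqref{eq:chain} gives
\begin{align*}
-\frac{\mathrm d}{\mathrm dt}\int\tu\,\beta_\delta(u)&=\cE_t\big(u,\tu\beta_\delta'(u)\big)-\cE_t\big(\tu,\beta_\delta(u)\big)\\
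&=\int\big[\tu_y\,\ell(u_x+\delta,u_y+\delta)+\tu_x\,\ell(u_y+\delta,u_x+\delta)\big]\,a\dd\mu .
\end{align*}
Integrate over a time interval and let $\delta\searrow0$. On the left, $\beta_\delta(u)\to u\log u$ uniformly and $\tu(t)\in L^1$. On the right, the formula $\ell(r+\delta,r'+\delta)=\int_{r'}^r\frac{r-\rho}{\rho+\delta}\dd\rho$ shows that the integrand increases to that of \eqref{eq:A}. This proves the claims on $A$. Reversing time gives those on $\tA$.
\end{proof}

The following algebraic inequality controls the derivative of \eqref{eq:functional}. For $\theta\in(0,1)$ put
\begin{equation}\label{eq:K}
\gamma=1-|2\theta-1|,\qquad K=\begin{cases}1,&\theta=1/2,\\4/\gamma,&\theta\ne1/2.\end{cases}
\end{equation}

\begin{lemma}\label{lem:alg}
Let $j,j',w_1,w_2\ge0$ and $W_1,W_2,v_1,v_2>0$. Put
\[
\xi=\theta\log\frac{W_2}{W_1}-\log\frac{v_2}{v_1},\qquad X=\frac{W_2v_1}{v_2},\qquad Y=\frac{W_1v_2}{v_1},
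\]
and $\Xi=(\sqrt X-\sqrt Y)^2+(\sqrt{W_1}-\sqrt{W_2})^2$. Then
\begin{align*}
(j-j')\xi+\gamma(\sqrt{w_1}-\sqrt{w_2})^2\le{}&\theta\big[\ell(j,w_1)+\ell(j',w_2)\big]+(1-\theta)\big[\ell(j,w_2)+\ell(j',w_1)\big]\\
&+\frac K2\Big(\frac{w_1}{W_1}+\frac{w_2}{W_2}\Big)\,\Xi .
\end{align*}
\end{lemma}

\begin{proof}
We may assume that all four values of $\ell$ are finite. Let $r_i=w_i/W_i$, $\rho_1=r_1^\theta r_2^{1-\theta}$ and $\rho_2=r_2^\theta r_1^{1-\theta}$. We apply Young's inequality $j\xi-j\log(j/c)+j\le ce^\xi$ with $c=w_1^\theta w_2^{1-\theta}$. Since $ce^\xi=\rho_1X$, it gives
\[
j\xi-\theta\ell(j,w_1)-(1-\theta)\ell(j,w_2)\le\rho_1X-\theta w_1-(1-\theta)w_2 .
\]
Add the corresponding inequality for $j'$, in which the indices are exchanged. As $\rho_1\rho_2XY=w_1w_2$, the right-hand sides add up to
\[
\rho_1X+\rho_2Y-w_1-w_2=N^2-(\sqrt{w_1}-\sqrt{w_2})^2,\qquad N=\big|\sqrt{\rho_1X}-\sqrt{\rho_2Y}\big| .
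\]
It remains to show that
\begin{equation}\label{eq:N}
N^2\le(1-\gamma)(\sqrt{w_1}-\sqrt{w_2})^2+\tfrac K2(r_1+r_2)\,\Xi .
\end{equation}
For $\theta=1/2$ this is clear, because $N^2=\sqrt{r_1r_2}\,(\sqrt X-\sqrt Y)^2$.

For general $\theta$, the number $\omega=(W_1W_2)^{1/4}$ lies between $\sqrt X$ and $\sqrt Y$, and also between $\sqrt{W_1}$ and $\sqrt{W_2}$. Since $\rho_i,r_i\le r_1+r_2$, we obtain
\begin{align*}
N&\le\omega|\sqrt{\rho_1}-\sqrt{\rho_2}|+\sqrt{r_1+r_2}\,|\sqrt X-\sqrt Y|,\\
\omega|\sqrt{r_1}-\sqrt{r_2}|&\le|\sqrt{w_1}-\sqrt{w_2}|+\sqrt{r_1+r_2}\,|\sqrt{W_1}-\sqrt{W_2}| .
\end{align*}
Moreover $|\sqrt{\rho_1}-\sqrt{\rho_2}|\le(1-\gamma)|\sqrt{r_1}-\sqrt{r_2}|$. This is trivial if $r_1r_2=0$. Otherwise it is the inequality $\sinh((1-\gamma)z)\le(1-\gamma)\sinh z$ for $z=\frac14|\log(r_1/r_2)|$. Altogether,
\[
N\le(1-\gamma)|\sqrt{w_1}-\sqrt{w_2}|+\sqrt{2(r_1+r_2)\Xi}.
\]
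Now \eqref{eq:N} follows from $((1-\gamma)z+z')^2\le(1-\gamma)z^2+z'^2/\gamma$.
\end{proof}

We can now prove the central estimate of the article. We write $P^b$ for the solution operators that belong to a coefficient $b$.

\begin{theorem}\label{thm:comp}
Assume \eqref{D1}, and let $a$ satisfy \eqref{aup} and \eqref{coer} on $(0,1)$. Then $P_{0,1}$ has a bounded kernel $p(y,1;x,0)$. Let $b$ be a symmetric coefficient with $\Lambda<\lambda_1\le b\le\Lambda_1$, let $m$ be an $M$-mollifier, and let
\[
v(t)=\kappa+P^b_{0,t}v_0,\qquad\kappa>0,\quad0\le v_0\in L^1\cap L^\infty .
\]
Then at every Lebesgue point $(x,y)$ of the kernel
\begin{equation}\label{eq:comp}
\log p(y,1;x,0)\le C+\log q_1(0)+\big(m*\log v(1)\big)(y)-\big(m*\log v(0)\big)(x),
\end{equation}
where $C$ depends only on $D,M,\lambda,\Lambda,\lambda_1,\Lambda_1$.
\end{theorem}

\begin{proof}
Let $f,g$ be bounded probability densities with $Z=\int gP_{0,1}f>0$. We apply Lemma~\ref{lem:entropy} to $f$ and $g/Z$, so that $\int w(t)=1$ for all $t$. We have $A+\tA=S(w)$ and $\sqrt w\le u+\tu\in L^1$. By Jensen's inequality, $-A(1)\le\log\int g/Z$ and $-\tA(0)\le\log\int f$. Thus
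\begin{equation}\label{eq:Z}
\log Z\le A(1)+\tA(0).
\end{equation}

\emph{Step 1: Choice of parameters.} Let $\eps=\frac12\wedge\frac1{14}(\lambda_1/\Lambda-1)$ and
\[
\theta(t)=\begin{cases}1-\frac12\sqrt{t/\eps},&0\le t\le\eps,\\[2pt]\frac12,&\eps\le t\le1-\eps,\\[2pt]\frac12\sqrt{(1-t)/\eps},&1-\eps\le t\le1.\end{cases}
\]
Define $\gamma(t)$ and $K(t)$ by \eqref{eq:K}. Then $\int_0^1K=1+14\eps$, and $\gamma/|\theta'|=4(t\wedge(1-t))$ wherever $\theta'\neq0$. The function $\vartheta(t)=(1+14\eps)^{-1}\int_0^tK$ is a homeomorphism of $[0,1]$ with
\begin{equation}\label{eq:speed}
\Lambda K\le\lambda_1\vartheta' .
\end{equation}
Put $V(t)=v(\vartheta(t))$. Since $\vartheta$ is locally bi-Lipschitz in $(0,1)$, the function $V-\kappa$ belongs to $\cW$ on compact subintervals. It also belongs to $C([0,1];L^2)$.

\emph{Step 2: A differential inequality.} Let $W=m*w\in\cW$ and $\delta>0$. For a.e.\ $t$, the function $\phi=\theta\log(1+W/\delta)-\log(V/\kappa)$ belongs to $\cF$, and by \eqref{eq:w}
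\[
\langle\partial_tW,\phi\rangle=\int m(z)\int(j_{xy}-j_{yx})(\phi_{y+z}-\phi_{x+z})\,a\dd\mu\dd z .
\]
We apply Lemma~\ref{lem:alg} with
\begin{gather*}
(j,j',w_1,w_2)=(j_{xy},j_{yx},w_x,w_y),\\
(W_1,W_2,v_1,v_2)=(W_{x+z}+\delta,\,W_{y+z}+\delta,\,V_{x+z},\,V_{y+z}),
\end{gather*}
so that $\xi=\phi_{y+z}-\phi_{x+z}$, and integrate against $m(z)\,a\dd\mu\dd z$. In the last term we bound $a$ by $\Lambda$ and substitute $(x,y)\mapsto(x-z,y-z)$. After this substitution $\Xi$ does not depend on $z$, and
\[
\frac12\int m(z)\Big(\frac{w_{x-z}}{W_x+\delta}+\frac{w_{y-z}}{W_y+\delta}\Big)\dd z\le1 .
\]
Using \eqref{eq:A}, \eqref{eq:tA} and \eqref{eq:fisher}, we arrive at
\begin{equation}\label{eq:step2}
\langle\partial_tW,\phi\rangle+\gamma\,\cE_t(\sqrt w)\le\theta\tA'-(1-\theta)A'+\Lambda K\big(\cR(V,W+\delta)+M\big).
\end{equation}
In particular $\cE_t(\sqrt w)<\infty$ for a.e.\ $t$. Applying \eqref{coer} to $\sqrt{w+\rho}-\sqrt\rho\in\cF$ and letting $\rho\searrow0$, we see that $\sqrt w\in\cF$ for these $t$.

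Let $H(t)=\int W\log V$. Since $\int W=1$, the chain rule \eqref{eq:chain} gives
\[
S_\delta(W)'=\langle\partial_tW,\log(1+W/\delta)\rangle,\qquad H'=\langle\partial_tW,\log(V/\kappa)\rangle-\vartheta'\,\cE^b_{\vartheta(t)}(V,W/V).
\]
Writing $W/V=(W+\delta)/V-\delta/V$ and using \eqref{eq:picone} and \eqref{eq:fisher}, we find
\[
\cE^b_{\vartheta(t)}(V,W/V)\le\Lambda_1M-\lambda_1\cR(V,W+\delta)+\delta\kappa^{-2}\,\cE^b_{\vartheta(t)}(V).
\]
We insert these formulas into \eqref{eq:step2}. By \eqref{eq:speed}, the terms that contain $\cR$ have a nonpositive sum. Therefore
\begin{equation}\label{eq:diff}
(1-\theta)A'-\theta\tA'+\theta S_\delta(W)'-H'+\gamma\,\cE_t(\sqrt w)\le\vartheta'\big(2\Lambda_1M+\delta\kappa^{-2}\cE^b_{\vartheta(t)}(V)\big).
\end{equation}

\emph{Step 3: Integration.} The functions $A$, $\tA$, $S_\delta(W)$ and $\theta$ are absolutely continuous on $[0,1]$. The function $H$ is continuous on $[0,1]$ and locally absolutely continuous in $(0,1)$. Also, $\int_0^1\cE^b_t(v)\dd t\le\|v_0\|_2^2$. Integrating \eqref{eq:diff} by parts, with $\theta(0)=1$ and $\theta(1)=0$, we get
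\begin{align*}
A(1)+\tA(0)\le{}&H(1)-H(0)+S_\delta(W(0))+2\Lambda_1M+\delta\kappa^{-2}\|v_0\|_2^2\\
&+\int_0^1\Big[|\theta'|\big(S(w)-S_\delta(W)\big)-\gamma\,\cE_t(\sqrt w)\Big]\dd t .
\end{align*}
Where $\theta'\ne0$, we use Lemma~\ref{lem:LS} with $r=\gamma/|\theta'|\le2$. The last integral is then at most
\[
\int_0^1|\theta'|\Big[2\Lambda M+\log(DM)+n\log\Big(1+\frac1{4\lambda(t\wedge(1-t))}\Big)\Big]\dd t ,
\]
which is a finite constant. By \eqref{eq:beta}, $S_\delta(W(0))\le\log(Mq_1(0)+\delta)+1$. Further, $H(t)=\int w(t)\,(m*\log V(t))$, and the probability densities $w(0)$ and $w(1)$ are supported in $\supp f$ and $\supp g$. We let $\delta\searrow0$ and conclude from \eqref{eq:Z} that
\[
\log\int gP_{0,1}f\le C+\log q_1(0)+\sup_{\supp g}m*\log v(1)-\inf_{\supp f}m*\log v(0).
\]

Mollifiers exist by Lemma~\ref{lem:moll}, so the choice $v_0=0$ shows that $P_{0,1}$ is bounded from $L^1$ to $L^\infty$. Hence it has a bounded kernel. The functions $m*\log v(t)$ are continuous, because $\log v(t)$ is bounded. We obtain \eqref{eq:comp} by taking for $f$ and $g$ the normalized indicator functions of balls that shrink to $x$ and $y$.
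\end{proof}

\subsection{The upper bound}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
We may assume that $\eta=0$, $s=1$ and that \eqref{D1} holds. Let $\tau=1\wedge\frac13(\Lambda'-\Lambda)$ and let $m$ be as in Lemma~\ref{lem:moll}. Given a Lebesgue point $(x,y)$, we apply Theorem~\ref{thm:comp} with the constant coefficient $b=\Lambda'-2\tau>\Lambda$ and with $v_0=m(\cdot-x)$. By \eqref{eq:Sm},
\[
\big(m*\log v(0)\big)(x)\ge S(m)\ge\log q_1(0)-\log M .
\]
Since $v(1)=\kappa+q_b*v_0$ and $m\le Dq_\tau$, Jensen's inequality gives
\[
\big(m*\log v(1)\big)(y)\le\log\big(\kappa+(m*q_b*m)(y-x)\big)\le\log\big(\kappa+D^2q_{\Lambda'}(y-x)\big).
\]
Insert both bounds into \eqref{eq:comp} and let $\kappa\searrow0$.
\end{proof}

\subsection{The lower bound}
Throughout this subsection we assume \eqref{D1}. We need a mollifier that satisfies a weighted Poincar\'e inequality, and we first construct a substitute for the unit ball. Let
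\[
\varrho(x)=1-\frac{q_1(x)}{q_1(0)},\qquad B=\Big\{\varrho\le\frac1{8D}\Big\}.
\]
The function $\varrho$ is continuous and even, and it is an average of the functions $1-\cos(\xi\cdot x)$. Hence $\varrho(x+y)\le2\varrho(x)+2\varrho(y)$. From $e^{-\psi}-e^{-(1+t)\psi}\le t\psi e^{-\psi}\le te^{-\psi/2}$ we get
\begin{equation}\label{eq:moment}
\int\varrho\,q_t=\frac{q_1(0)-q_{1+t}(0)}{q_1(0)}\le Dt,\qquad t>0 .
\end{equation}
For $t=1/(16D^2)$ this implies $\frac12\le\int_Bq_t\le q_t(0)|B|$. On the other hand, $q_1\ge\frac12q_1(0)$ on $B$. With \eqref{eq:poly} we obtain
\begin{equation}\label{eq:vol}
c(D)\le q_1(0)\,|B|\le2 .
\end{equation}

Let $Rf=\int_0^\infty e^{-t}q_t*f\dd t$ be the resolvent. For $f\in L^2$ we have $Rf\in\cF$ and
\begin{equation}\label{eq:res}
\cE(Rf,\phi)+\int\phi\,Rf=\int f\phi,\qquad\phi\in\cF .
\end{equation}
By the Fourier representation, $q_t(0)-q_t(z)$ is nonincreasing in $t$. For $x,y\in B$ and $1\le t\le2$ it follows that
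\[
q_t(x-y)\ge q_2(0)-q_1(0)\varrho(x-y)\ge\frac{q_1(0)}{2D}.
\]
In view of \eqref{eq:vol}, there is thus $c_1=c_1(D)>0$ such that for all measurable $E\subset B$
\begin{equation}\label{eq:hit}
R\1_E\ge c_1|E|/|B|\qquad\text{on }B .
\end{equation}
For the rest of this subsection we set
\[
h=R\1_B,\qquad m=h^2/\|h\|_2^2 .
\]
Then $h$ is even, $0\le h\le1$ and $\int h=|B|$. Moreover $\cE(h)\le|B|$ by \eqref{eq:res}, and $\|h\|_2^2\ge c_1^2|B|$ by \eqref{eq:hit}. Together with \eqref{eq:vol}, this shows that $m$ is an $M$-mollifier with $M=M(D)$. Since $h|\log h|\le1$, we also have
\begin{equation}\label{eq:logh}
\int m\,|\log h|\le c_1^{-2}.
\end{equation}

\begin{lemma}\label{lem:poincare}
Let $\kappa,\sigma>0$ and $0\le v-\kappa\in\cF\cap L^\infty$. Suppose that $E=\{v\ge1\}\cap B$ satisfies $|E|\ge\sigma|B|$. Then
\[
\cR(v,m)\ge\frac{c_1\sigma}2\Big(\int m\log\frac hv\Big)_+^2 .
\]
\end{lemma}

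\begin{proof}
The function $\zeta=(\log(h/v))_+$ belongs to $\cF\cap L^\infty$ and vanishes on $E$. Let $F=h\zeta$. Where $h_xh_y>0$, the integrand of $\cR(v,h^2)$ equals $4h_xh_y\sinh^2(z/2)$ with $z=\log(h_y/v_y)-\log(h_x/v_x)$. Using \eqref{eq:res}, we deduce
\begin{equation}\label{eq:gs}
\cR(v,h^2)\ge\int h_xh_y(\zeta_y-\zeta_x)^2\dd\mu=\cE(F)-\cE(h,h\zeta^2)=\cE(F)+\|F\|_2^2-\int_Bh\zeta^2 .
\end{equation}
Let $c_0=c_1\sigma/2$ and $k=R\1_{B\setminus E}$. By \eqref{eq:hit}, we have $k+c_0\le h-c_0\le(1-c_0)h$ on $B$. Hence
\[
\frac1{1-c_0}\int_Bh\zeta^2\le\int_{B\setminus E}\frac{F^2}{k+c_0}=\cE\Big(k,\frac{F^2}{k+c_0}\Big)+\int\frac{kF^2}{k+c_0}\le\cE(F)+\|F\|_2^2,
\]
where we used \eqref{eq:res} and then \eqref{eq:picone} with $b\equiv1$. Now \eqref{eq:gs} gives $\cR(v,h^2)\ge c_0\|F\|_2^2$, that is, $\cR(v,m)\ge c_0\int m\zeta^2$. Jensen's inequality completes the proof.
\end{proof}

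For $\tau>0$ let $U_\tau=\{\varrho<\tau\}$. This is an open neighborhood of the origin.

\begin{lemma}[$G$-bound]\label{lem:G}
Assume \eqref{aup} and \eqref{alow}. There is $\tau_0=\tau_0(D,\lambda,\Lambda)\in(0,\frac14]$ with the following property. If $0<\tau\le\tau_0$, $x\in\R^d$, $\kappa>0$, and $f$ is a bounded probability density supported in $x+U_\tau$, then
\[
\big(m*\log(\kappa+P_{0,\tau}f)\big)(x)\ge\log q_1(0)-C(D,\lambda,\Lambda,\tau).
\]
\end{lemma}

\begin{proof}
After a translation, $x=0$. Let $u(t)=P_{0,t}f$. By Theorem~\ref{thm:main}(i), $u(t)\le C_0\,q_{2\Lambda t}*f$ with $C_0=C_0(D,\lambda,\Lambda)$. For $t\le\tau$, \eqref{eq:moment} yields
\[
\int_{\R^d\setminus B}u(t)\le8D\int\varrho\,u(t)\le16DC_0(2\Lambda D+1)\tau .
\]
Choose $\tau_0$ so that the right-hand side is at most $\frac12$. Then $\int_Bu(t)\ge\frac12$ by Lemma~\ref{lem:mass}. For $t\in[\tau/2,\tau]$, \eqref{eq:poly} and \eqref{eq:vol} give $u(t)\le C_0q_{\Lambda\tau}(0)\le C_1/|B|$. It follows that $v=4|B|(\kappa+u)$ satisfies
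\[
|\{v(t)\ge1\}\cap B|\ge\frac{|B|}{4C_1},\qquad t\in[\tau/2,\tau].
\]
Let $G(t)=\int m\log(h/v(t))$. By \eqref{eq:chain}, \eqref{eq:picone} and Lemma~\ref{lem:poincare},
\[
G'=\cE_t(v,m/v)\le\Lambda M-c_2G_+^2\qquad\text{a.e.\ in }[\tau/2,\tau],
\]
with $c_2=c_2(D,\lambda,\Lambda,\tau)>0$. The function $\tilde G(t)=G(t)-\Lambda Mt$ thus satisfies $\tilde G'\le-c_2\tilde G_+^2$. This forces $\tilde G(\tau)\le2/(c_2\tau)$, whatever the value of $\tilde G(\tau/2)$. Finally,
\[
\int m\log(\kappa+u(\tau))=\int m\log h-G(\tau)-\log(4|B|),
\]
and the claim follows from \eqref{eq:logh} and \eqref{eq:vol}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Again let $\eta=0$ and $s=1$. Fix $\tau\in(0,\tau_0]$ with $\lambda_1:=(1-2\tau)\lambda>\lambda'$. Let $x,y\in\R^d$ with $q_{\lambda'}(y-x)>0$, and let $f,g$ be bounded probability densities supported in $x+U_\tau$ and $y+U_\tau$. Put $u(t)=P_{0,t}f$ and $\tu(t)=P^*_{t,1}g$.

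We use Theorem~\ref{thm:comp} with the roles of the two equations exchanged. As first coefficient we take the constant $\lambda'$. Its kernel $q_{\lambda'}(y-x)$ is continuous, so every point is a Lebesgue point. For the second equation we take
\[
b(t)=(1-2\tau)\,a\big(\tau+(1-2\tau)t\big)\in[\lambda_1,\Lambda],\qquad v(t)=\kappa+u\big(\tau+(1-2\tau)t\big).
\]
Then \eqref{eq:comp} and Lemma~\ref{lem:G} give
\[
\big(m*\log(\kappa+u(1-\tau))\big)(y)\ge\log q_{\lambda'}(y-x)-C .
\]
Lemma~\ref{lem:G} for the time-reversed coefficient gives
\[
\big(m*\log(\kappa+\tu(1-\tau))\big)(y)\ge\log q_1(0)-C .
\]
By monotone convergence, both inequalities hold with $\kappa=0$. Jensen's inequality for the measure $m(y-z)\dd z$ now yields
\[
\log\int u(1-\tau)\tu(1-\tau)\ge\big(m*\log u(1-\tau)\big)(y)+\big(m*\log\tu(1-\tau)\big)(y)-S(m).
\]
The integral on the left equals $\int gP_{0,1}f$, and $S(m)\le\log(Mq_1(0))$. We have shown that
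\begin{equation}\label{eq:lowerfg}
\int gP_{0,1}f\ge c\,q_{\lambda'}(y-x)\qquad\text{if }\supp f\subset x+U_\tau,\ \supp g\subset y+U_\tau .
\end{equation}
Lebesgue's differentiation theorem gives \eqref{eq:lower}.
\end{proof}

\subsection{Necessity of doubling, and stable measures}

\begin{proof}[Proof of Theorem~\ref{thm:main}(iii)]
For a constant coefficient $a$ we have $p(y,s;x,\eta)=q_{a(s-\eta)}(y-x)$, which is continuous. Taking $x=y$, either hypothesis gives constants $k>1$ and $c,C>0$ with $q_t(0)\le Cq_{kt}(0)$ for $0<t<cT$. Finitely many iterations give \eqref{D} for $0<t<c'T$. If $T<\infty$, the remaining times lie in a compact subset of $(0,\infty)$, on which $q_t(0)/q_{2t}(0)$ is continuous.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable} and of \eqref{eq:product}]
The exponent $\psi$ is $\alpha$-homogeneous and positive off the origin, so \eqref{D} holds with $D=2^{d/\alpha}$. Choose an integer $k\ge1$ with $2^{-k}<\lambda\le\Lambda<2^k$, and apply Theorem~\ref{thm:main} with $\lambda'=2^{-k}$ and $\Lambda'=2^k$. By Lemma~\ref{lem:stable}, $q_{2^kt}\le C^kq_t$ and $q_{2^{-k}t}\ge C^{-k}q_t$. This proves Theorem~\ref{thm:stable}.

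For $\psi(\xi)=\sum_i|\xi_i|^{\alpha_i}$, the density $q_t$ is a product of one-dimensional stable densities. So \eqref{D} and $q_{2t}\le Cq_t$ hold again, and the same argument gives $p\asymp q$. The classical one-dimensional bounds \cite{BlGe60} turn this into \eqref{eq:product}.
\end{proof}

\begin{remark}
The conjecture in \cite{KKK22} does not explicitly require the stable process $Z$ to be symmetric. It holds for every non-degenerate strictly stable $Z$, with a constant that may depend on $Z$.

Indeed, suppose that the L\'evy measure $\nu_Z$ is comparable to a symmetric jump intensity. Then it is comparable to $\nu=\nu_Z+\check\nu_Z$, where the check denotes reflection, say $\nu_Z\ge\eps\nu$ with $0<\eps<\frac12$. The density of $Z_1$ equals $q_\eps*\pi$, where the probability measure $\pi$ satisfies $\pi*\check\pi=q_{1-2\eps}$. By \eqref{eq:lowerfg} for $a\equiv1$ and by Lemma~\ref{lem:stable}, we have $q_1(\cdot+z)\ge cq_{1/2}\ge c'q_1$ for all $z$ near $0$. Iteration and scaling give $q_\eps(\cdot+z)\asymp q_\eps$, uniformly for bounded $z$, and $q_\eps*\pi$ inherits this property. Hence
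\[
q_\eps\le C\,q_\eps*\pi\le C^2\,q_\eps*\pi*\check\pi=C^2q_{1-\eps}.
\]
By Lemma~\ref{lem:stable} and scaling, the density of $Z_t$ is comparable to $q_t$, and Theorem~\ref{thm:stable} applies.
\end{remark}

\section{Extensions: Diffusion parts and on-diagonal hypotheses}\label{sec:ext}

We first allow the L\'evy process to have a Gaussian component. Let $Q$ be a real $d\times d$ matrix, possibly singular, and write $\partial f=Q\nabla f$. We add $|Q\xi|^2$ to $\psi(\xi)$. Accordingly, we add
\[
\int\partial f\cdot\partial g\dd x\quad\text{to }\cE(f,g),\qquad\qquad\int\ba(t,x)\,\partial f\cdot\partial g\dd x\quad\text{to }\cE_t(f,g),
\]
where $\ba$ is a measurable field of symmetric, nonnegative definite matrices. Condition \eqref{aup} now includes $\ba\le\Lambda I$, and \eqref{alow} includes $\ba\ge\lambda I$.

\begin{theorem}\label{thm:diffusion}
Theorem~\ref{thm:main} holds in this setting, that is, for every symmetric L\'evy process on $\R^d$.
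\end{theorem}

For $\nu=0$ and $Q=I$ this is \eqref{eq:Aronson}, and the range $\Lambda'>\Lambda$ is the one known from Davies' method \cite{Dav89}. The theorem also extends the bounds of \cite{KaKa21} to time-dependent coefficients.

\begin{proof}
We go through all places where the explicit shape of the forms was used and supply the local terms. The operator $\partial$ obeys the usual product and chain rules, and $\partial f=0$ a.e.\ on $\{f=0\}$. Write $|e|_\ba^2=\ba e\cdot e$.

\emph{Section~\ref{sec:prelim}.} We add $\int|\partial\sqrt W-\sqrt W\,\partial\log v|^2\dd x$ to $\cR(v,W)$. Then \eqref{eq:picone} persists, because for every coefficient matrix
\[
|\partial\sqrt W-\sqrt W\,\partial\log v|_\ba^2=|\partial\sqrt W|_\ba^2-\ba\,\partial v\cdot\partial(W/v).
\]
For \eqref{eq:fisher}, the Cauchy--Schwarz inequality gives $|\partial W|^2\le4W\,(w*|\partial\sqrt m|^2)$. In Lemma~\ref{lem:LS} we have $\int|\partial F^z|_\ba^2\dd z\le|\partial\sqrt w|_\ba^2+\Lambda w\|\partial\sqrt m\|_2^2$, since the mixed term contains the factor $\int\sqrt m\,\partial\sqrt m=0$. In the proof of Lemma~\ref{lem:mass}, the local term is estimated together with the short jumps, using $|\partial u|_\ba^2=(u+\delta)\,\ba\,\partial u\cdot\partial\log(u+\delta)$.

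\emph{Lemma~\ref{lem:entropy}.} On $\{w>0\}$ put $e=\partial u/u$ and $\tilde e=\partial\tu/\tu$. The same computation adds
\[
\int_{\{w>0\}}w\,\ba(\tilde e-e)\cdot\partial\phi,\qquad\int_{\{w>0\}}w|e|_\ba^2,\qquad\int_{\{w>0\}}w|\tilde e|_\ba^2
\]
to the right-hand sides of \eqref{eq:w}, \eqref{eq:A} and \eqref{eq:tA}, respectively. The local part of $\cE_t(\sqrt w)$, understood as the increasing limit of that of $\cE_t(\sqrt{w+\rho})$ as $\rho\searrow0$, is $\frac14\int_{\{w>0\}}w|e+\tilde e|_\ba^2$.

\emph{Inequality \eqref{eq:step2}.} Since $\gamma/2=\theta\wedge(1-\theta)$, for every $\xi\in\R^d$
\[
\ba(\tilde e-e)\cdot\xi+\frac\gamma4|e+\tilde e|_\ba^2\le\frac\gamma2\big(|e|_\ba^2+|\tilde e|_\ba^2\big)+\frac{|\xi|_\ba^2}\gamma\le\theta|\tilde e|_\ba^2+(1-\theta)|e|_\ba^2+\frac\Lambda\gamma|\xi|^2 .
\]
We take $\xi=\partial\phi(x+z)$ and integrate against $w(x)m(z)\dd x\dd z$. The last term becomes $\Lambda\gamma^{-1}\int W|\partial\phi|^2$. With $\Omega=\sqrt{W+\delta}$ we have $\Omega\,\partial\phi=(\partial\Omega-\Omega\,\partial\log V)+(2\theta-1)\partial\Omega$. Hence
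\[
\gamma^{-1}W|\partial\phi|^2\le K\big(|\partial\Omega-\Omega\,\partial\log V|^2+|\partial\Omega|^2\big),
\]
and \eqref{eq:step2} follows by adding the local and nonlocal contributions.

\emph{Inequality \eqref{eq:gs}.} Its local counterpart is
\[
|\partial h-h\,\partial\log v|^2\ge h^2|\partial\zeta|^2=|\partial F|^2-\partial h\cdot\partial(h\zeta^2).
\]

All other steps use only these statements, the Markov property of the forms, and the Fourier representations of $q_t$ and $\cE$.
\end{proof}

For time-independent pure jump operators, coercivity can be weakened to an on-diagonal bound. Under \eqref{D} such a bound is also necessary for \eqref{eq:upper}. For the isotropic case, see \cite{BGK09}.

\begin{theorem}\label{thm:ondiag}
Assume \eqref{D} with $T=\infty$, and let $a$ be independent of time and satisfy \eqref{aup}. Let $(P_t)$ be the semigroup of the closure of $(\cE^a,\cF)$. If $\|P_t\|_{1\to\infty}\le C_0q_t(0)$ for all $t>0$, then its kernel satisfies \eqref{eq:upper} for every $\Lambda'>\Lambda$, with $C=C(D,C_0,\Lambda,\Lambda')$.
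\end{theorem}

\begin{proof}
The form is closable by Fatou's lemma, and its closure is a Dirichlet form. We have $\|P_{r/2}\|_{2\to\infty}^2=\|P_r\|_{1\to\infty}$. So the theorem of Davies quoted in the proof of Lemma~\ref{lem:LS} gives \eqref{eq:LS} for $\cE^a$, with $C_0q_r(0)$ in place of $q_{\lambda r}(0)$. The same inequality then holds for the larger coefficients $a+\eps$, where $0<\eps\le(\Lambda'-\Lambda)/2$.

These coefficients are coercive and bounded by $(\Lambda+\Lambda')/2$. In the proof of Theorem~\ref{thm:main}(i), the value of $\lambda$ affects the constant only through \eqref{eq:LS}. Hence \eqref{eq:upper} holds for $a+\eps$, uniformly in $\eps$. If closed nonnegative forms decrease to a closable form, their semigroups converge strongly to the semigroup of its closure \cite[Theorem VIII.3.11]{Kat95}. We may therefore let $\eps\searrow0$.
\end{proof}

\section{Appendix}\label{sec:app}

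\begin{proof}[Proof of Lemma~\ref{lem:mass}]
Let $u(t)=P_{\eta,t}f$. Fix $\chi\in C_c^\infty(\R^d)$ with $0\le\chi\le1$ and $\chi(0)=1$, and put $\chi^L=\chi(\cdot/L)$ for $L\ge2$. It suffices to show that
\[
\int(f-u(s))\chi^L=\int_\eta^s\cE_t(u,\chi^L)\dd t\longrightarrow0\qquad\text{as }L\to\infty .
\]
In this proof $C$ may depend on everything except $L$. Since $\|u(t)\|_1\le\|f\|_1$, the pairs with $|x-y|>1$ contribute at most $C\int_{|z|>1}(1\wedge|z|/L)\,\nu(\mathrm dz)$, which tends to $0$.

For the remaining pairs let $\delta=L^{-d}$. Formula \eqref{eq:chain} with $\Phi(u)=(u+\delta)\log(1+u/\delta)-u\ge0$ gives
\[
\int_\eta^s\cE_t\big(u,\log(u+\delta)\big)\dd t\le\int\Phi(f)\le\|f\|_1\log(1+\|f\|_\infty/\delta)\le C\log L .
\]
Moreover,
\[
(u_y-u_x)^2\le(u_x+u_y+\delta)(u_y-u_x)\big(\log(u_y+\delta)-\log(u_x+\delta)\big).
\]
By the Cauchy--Schwarz inequality, the square of their contribution is at most
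\[
C\log L\int_\eta^s\int_{|x-y|\le1}(u_x+u_y+\delta)(\chi^L_y-\chi^L_x)^2\dd\mu\dd t\le C\,\frac{\log L}{L^2}\,\big(\|f\|_1+\delta L^d\big),
\]
which also tends to $0$.
\end{proof}

The proof of Lemma~\ref{lem:stable} starts from the classical fact that symmetric stable laws are mixtures of Gaussian laws, see \cite{SaTa94}. We then observe that $d$ increments of the random covariance matrix control all the others.

\begin{proof}[Proof of Lemma~\ref{lem:stable}]
There is a finite measure $\sigma$ on the unit sphere such that $\psi(\xi)=\int|\xi\cdot\omega|^\alpha\sigma(\mathrm d\omega)$. Let $(s_i,r_i,\omega_i)$ be a Poisson point process on $(0,\infty)^2\times S^{d-1}$ with intensity $c_\alpha\dd s\,r^{-1-\alpha/2}\dd r\,\sigma(\mathrm d\omega)$, and set
\[
\Sigma_t=\sum_{s_i\le t}r_i\,\omega_i\omega_i^{\mathsf T}.
\]
The sum converges because $\alpha/2<1$. The process $\Sigma$ has independent, stationary, nonnegative definite increments, and $N\Sigma_t$ has the law of $\Sigma_{N^{\alpha/2}t}$ for every $N>0$. For a suitable $c_\alpha$, the exponential formula for Poisson processes gives
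\[
\mathbb E\,e^{-\frac12\xi\cdot\Sigma_t\xi}=e^{-t\psi(\xi)} .
\]
The right-hand side is integrable in $\xi$, so $\Sigma_t$ is almost surely invertible. By Fubini's theorem, $q_t(x)=\mathbb E\,\varphi_{\Sigma_t}(x)$ for every $x$, where $\varphi_\Sigma$ denotes the centered Gaussian density with covariance $\Sigma$. The formula for $\varphi_\Sigma$ shows that
\begin{equation}\label{eq:gauss}
\Sigma\le\Sigma'\le N\Sigma\quad\Longrightarrow\quad\varphi_\Sigma\le N^{d/2}\varphi_{\Sigma'} .
\end{equation}
The choice $\Sigma'=N\Sigma_t$ with $N=(t'/t)^{2/\alpha}$ proves the second assertion.

For the first assertion we use $\alpha<2$ to fix an integer $k=k(d,\alpha)\ge d$ with
\[
N:=\Big(\frac k{2d}\Big)^{2/\alpha}\ge kd^2 .
\]
Write $\Sigma_{2t}=\Delta_1+\dots+\Delta_k$, where the $\Delta_i$ are the increments over consecutive intervals of length $2t/k$. For $I\subset\{1,\dots,k\}$ let $\Delta_I=\sum_{i\in I}\Delta_i$.

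Each $\Delta_i$ is a sum of $d$ matrices of the form $ee^{\mathsf T}$. Among the resulting $kd$ vectors, which span $\R^d$, choose $e_1,\dots,e_d$ with maximal $|\det(e_1,\dots,e_d)|$. By Cramer's rule, each of the $kd$ vectors $e$ is a linear combination of $e_1,\dots,e_d$ with coefficients in $[-1,1]$. Hence $ee^{\mathsf T}\le d\sum_le_le_l^{\mathsf T}$. Consequently there is a random set $I$ with $|I|=d$ such that
\[
\Sigma_{2t}\le kd^2\Delta_I\le N\Delta_I\le N\Sigma_{2t}.
\]
By \eqref{eq:gauss}, almost surely
\[
\varphi_{\Sigma_{2t}}\le N^{d/2}\sum_{|I|=d}\varphi_{N\Delta_I}.
\]
For each fixed $I$, the matrix $N\Delta_I$ has the law of $N\Sigma_{2td/k}$, which by the choice of $N$ is the law of $\Sigma_t$. Taking expectations, we obtain $q_{2t}\le\binom kdN^{d/2}q_t$.
\end{proof}

\end{document}
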